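\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cx}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\rtp}{r_{\mathrm{tp}}}
\newcommand{\Irod}{I_{\mathrm{rod}}}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\TP}{TP}
\DeclareMathOperator{\crs}{cr}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}
\title[Plectonemic ground states of impermeable rods]
{Plectonemic ground states\\ of a bending-torsion model\\ for impermeable rods}
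\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed elastic rods of prescribed knot type and linking number whose self-penetration is prevented by a positive thickness or by a tangent-point potential.

For thin, strongly twisted rods we determine the minimal energy to leading order and prove that minimizers are plectonemes: all but a vanishing fraction of the rod forms double helices of explicit radius, pitch, and handedness. Nothing is assumed about the shape or the contact set.

The proof rests on a sharp bound for the writhe within a knot class, which we derive from the HOMFLYPT polynomial. The same skein relation answers a question of Hass and Lagarias on the writhe of unknotted polygons.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A cable that is twisted many times and then closed to a loop does not stay round. It doubles back on itself and winds up into a double helix, a so-called \emph{plectoneme}. The same shape is familiar from supercoiled DNA.

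The usual explanation is that the rod converts twist into writhe, and that a double helix stores writhe with little bending. This explanation compares a few model shapes. It does not exclude that some other arrangement, for instance a dense weave of almost straight strands, does better.

In this paper we prove that for thin rods no other arrangement does. We use the bending-torsion model simulated by Bartels and Reiter~\cite{BR}. Given a tame knot class $K$, a length $L>0$, a ratio of rigidities $\varkappa>0$, and an integer $n$, we let
\[
\Irod[y,b]=\frac\varkappa2\int_0^L|y''|^2\dd s+\frac12\int_0^L\big(b'\cdot(y'\times b)\big)^2\dd s
\]
and consider the problem
\begin{equation}\label{eq:P}\tag{$\mathrm P_q$}
\left\{
\begin{array}{l}
\text{Minimize}\quad E[y,b]=
\begin{cases}
\Irod[y,b]+\varrho\TP_q(y)&\text{if }2<q<\infty,\\
\Irod[y,b]\ \text{ subject to }\Delta_\infty(y)\ge\delta&\text{if }q=\infty,
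\end{cases}\\[5mm]
\text{among all $L$-periodic }(y,b)\in H^2\times H^1\text{ with }|y'|=|b|=1,\ y'\perp b,\\[1mm]
y\text{ embedded of type }K,\text{ and }\Lk(y,b)=n.
\end{array}\right.
\end{equation}
Here $\TP_q$ is the tangent-point energy, $\varrho>0$ is its weight, and $\Delta_\infty$ is the thickness. By reflection we may assume $n\ge0$, and we put $\omega=2\pi n/L$. For finite $q$ the role of $\delta$ is played by the radius at which bending and repulsion balance, see~\eqref{eq:delta}.

Our main result, Theorem~\ref{thm:main}, concerns the regime
\begin{equation}\label{eq:regime}
\delta n/L\to0,\qquad \delta n^2/L\to\infty .
\end{equation}
The first condition makes the strands of a plectoneme nearly parallel, and the second one makes its end loops negligible. We show that
\[
\inf E=(1+o(1))\,\frac{q+1}{q-1}\cdot\frac{8\pi^4\varkappa\,\delta^2n^4}{L^3},
\]
where the first fraction is $1$ for $q=\infty$. Moreover, outside a set of length $o(L)$, minimizers look like a left-handed double helix of radius $\delta$ and pitch $L/n$. For $q=\infty$ we also find the order of magnitude of $\inf E$ for all $n$ and all small $\delta$ (Theorem~\ref{thm:scaling}).

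\subsection*{Plectonemes}

The energetic explanation of interwound helices goes back to Fuller~\cite{Fu}. It underlies the theory of supercoiled DNA by Marko and Siggia~\cite{MS} and the ply models of Thompson et al.~\cite{THN} and Clauvelin et al.~\cite{CAN1}. These works take the double helix as an ansatz and optimize its parameters. The value of the energy stated above is the one this ansatz predicts. Coleman and Swigon~\cite{CS} computed equilibria of twisted rings with points and lines of contact and examined their local stability. In the gradient flow simulations of~\cite{BR} a plectoneme emerges without being prescribed.

We are not aware of an earlier lower bound that matches the energy of the ansatz in the regime~\eqref{eq:regime}, even up to a constant factor.

\subsection*{Impermeability}

Closed equilibria without contact have been described by Ivey and Singer~\cite{IS}. Under a thickness constraint, Gonzalez et al.~\cite{GMSM} proved existence of minimizers, and Schuricht and von der Mosel~\cite{SM} derived the Euler--Lagrange equations. For thin knotted wires without twist, limit shapes are known in several knot classes, see Gerlach et al.~\cite{GRM}, Reiter and von der Mosel~\cite{RM}, and Miura~\cite{Miu}.

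The characterization of twisted impermeable minimizers is raised as an open problem in~\cite{BR}, along with the suggestion that the choice of the self-avoiding functional should not matter qualitatively. In the regime~\eqref{eq:regime} we determine their local shape and find it to be the same for all $q$.

\subsection*{Bounds on the writhe}

The writhe of a curve of thickness $\delta$ is at most $C(L/\delta)^{4/3}$, see Buck and Simon~\cite{BS} and Cantarella et al.~\cite{CDG}. The exponent cannot be lowered if the knot type is allowed to vary. Twisted bundles of equally oriented strands also store writhe more cheaply than a plectoneme. So the lower energy bound has to use the knot type.

We prove in Theorem~\ref{thm:writhe} that
\begin{equation}\label{eq:intro}
|\Wr(y)+j|\le\frac{1+\eps}{2\pi}\Big(\frac{L^3}{\delta^2}\int_0^L|y''|^2\dd s\Big)^{1/4}+\frac C\eps\int_0^L|y''|\dd s
\end{equation}
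for all $\eps\in(0,1]$. The constant $C$ does not depend on $K$, and $j$ is any exponent of the zeroth coefficient of the HOMFLYPT polynomial of $K$. For the unknot, $j=0$. The factor $1/(2\pi)$ is optimal in every knot class.

The main step is topological. Up to a multiple of the total curvature, $\Wr+j$ is bounded by the winding of oppositely oriented strands about each other, where each piece of the curve has \emph{at most one partner}. The closest earlier results are the inequality of Morton~\cite{Mo} and Franks and Williams~\cite{FW}, which bounds the same quantity for a diagram by the number of Seifert circles, and Diao's estimate of the braid index by the ropelength~\cite{Di}. A recursion over subarcs similar to ours appears in Vertigan's algorithm for the zeroth coefficient, see Przytycki~\cite{Pr}. Splitting two nearly parallel strands into their mean and their difference is an idea we take from Clauvelin et al.~\cite{CAN2}.

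\subsection*{Outline}

Section~\ref{sect:rods} collects the geometric and topological tools. In Section~\ref{sect:pairing} we bound the writhe of polygons (Proposition~\ref{prop:polygon}) and construct the pairing of strands (Proposition~\ref{prop:pairing}). Pairs of strands are analyzed in Section~\ref{sect:plies}. In Section~\ref{sect:writhe} we prove~\eqref{eq:intro} and show that near equality forces a plectoneme. Comparison curves are built in Section~\ref{sect:comparison}, and Section~\ref{sect:ground} contains the results on~\eqref{eq:P}.

\subsection*{Notation}

Unless stated otherwise, a \emph{curve} is an embedding $y\in H^2(\R/L\Z,\R^3)$ with $|y'|=1$. We write
\[
B(y)=\int_0^L|y''|^2\dd s,\qquad \TC(y)=\int_0^L|y''|\dd s .
\]
By the inequalities of Fenchel and Cauchy--Schwarz, $2\pi\le\TC\le\sqrt{LB}$. Constants, including those in $O(1)$, are absolute in Section~\ref{sect:pairing}. They depend only on $q$ in Sections~\ref{sect:plies} and~\ref{sect:writhe}, and also on $K$ and $\varkappa$ afterwards.

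\section{Impermeable rods}\label{sect:rods}

\subsection{Twist and writhe}

Let $\beta=b'\cdot(y'\times b)$ and $\Tw(y,b)=\frac1{2\pi}\int_0^L\beta\dd s$. The linking number $\Lk(y,b)$ is that of $y$ and a small push-off in direction $b$. By C\u alug\u areanu's identity~\cite{Ca,Fu}, the difference $\Wr(y)=\Lk(y,b)-\Tw(y,b)$ is the writhe, which depends on $y$ alone. Hence, if $\Lk(y,b)=n$,
\begin{equation}\label{eq:reduced}
\Irod[y,b]\ge\frac\varkappa2B(y)+\frac{2\pi^2}L\big(n-\Wr(y)\big)^2 .
\end{equation}
Equality holds if $\beta$ is constant. For given $y$ and $n$ this can be achieved by rotating any periodic director about $y'$.

\subsection{Thickness}

The tangent-point radius is
\[
\rtp(s,t)=\frac{|y(t)-y(s)|^2}{2\dist\big(y(t)-y(s),\R y'(s)\big)} ,
\]
and we set
\[
\Delta_\infty(y)=\inf_{s\ne t}\rtp(s,t),\qquad
\TP_q(y)=\frac1{2^qq}\int_0^L\!\!\int_0^L\frac{\dd t\dd s}{\rtp(s,t)^q}.
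\]
We have $|y''|\le1/\Delta_\infty(y)$. For a smooth curve, $\Delta_\infty(y)\ge\delta$ holds if and only if $|y''|\le1/\delta$ and every chord that is perpendicular to the curve at both ends has length at least $2\delta$, see~\cite{GM,LSDR}.

For two parallel lines at distance $2\delta$, the tangent-point energy per unit length is $c_q(2\delta)^{1-q}$, where $c_q=\frac1q\int_\R(1+\tau^2)^{-q}\dd\tau$. Accordingly, for $2<q<\infty$ we define $\Delta_q(y)\ge0$ by
\begin{equation}\label{eq:Deltaq}
\TP_q(y)=c_qL\,\big(2\Delta_q(y)\big)^{1-q}.
\end{equation}

\subsection{Smooth approximation}\label{sect:approx}

Let $\Delta_q^*(y)$ be defined like $\Delta_q(y)$, with the infimum or the double integral restricted to those $(s,t)$ that satisfy $y'(s)\cdot y'(t)\le0$.

By mollifying, rescaling, and reparametrizing, any curve $y$ is the $H^2$-limit of smooth curves $y_i$ of the same knot type, cf.~\cite[Sect.~3]{BR}. Then $B$ and $\TC$ converge. So does $\Wr$, as one sees by projecting a fixed director onto the normal planes of $y_i$. For large $i$, all $(s,t)$ with $y_i'(s)\cdot y_i'(t)\le0$ lie in a fixed compact set off the diagonal, and there $1/\rtp$ converges uniformly. Thus
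\[
\liminf_{i\to\infty}\Delta_q^*(y_i)\ge\Delta_q(y).
\]

\subsection{Diagrams}

We project along $e_2$ and call $y\cdot e_3$ the \emph{height}. A crossing $(s,t)$ has the sign of $\det\big(y(s)-y(t),y'(s),y'(t)\big)$. The sum of the signs in a diagram $D$ is denoted by $w(D)$, and by $w(y)$ if $D$ is the projection of $y$.

A smooth curve is \emph{generic} if its projection is a regular knot diagram, the critical points of the height are nondegenerate, and all critical points and crossings lie at different heights. These heights are called \emph{special}. The number of critical points is denoted by $\nu$.

\begin{lemma}\label{lem:generic}
Any smooth curve can be rotated so that it is generic and satisfies $\nu\le\TC(y)$ and $|w(y)-\Wr(y)|\le\TC(y)$.
\end{lemma}

\begin{proof}
Almost every rotation makes $y$ generic. The mean of $\nu$ over all rotations is $\TC/\pi$, see Milnor~\cite{Mil}. The director $b=e_2\times y'/|e_2\times y'|$ has linking number $w(y)$, and
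\[
|\beta|=\frac{|e_2\cdot y'|\,|\det(e_2,y',y'')|}{|e_2\times y'|^2}\le\frac{|y''|}{|e_2\times y'|}.
\]
The mean of $1/|e_2\times y'|$ is $\pi/2$, so the mean of $|w-\Wr|=|\Tw|$ is at most $\TC/4$. Since $\frac1\pi+\frac14<1$, the claim follows from Markov's inequality.
\end{proof}

\subsection{The zeroth coefficient polynomial}

The HOMFLYPT polynomial $P(a,z)$ is the invariant of oriented links that equals $1$ on the unknot and satisfies $aP_+-a^{-1}P_-=zP_0$. We use the following facts from Lickorish and Millett~\cite{LM}. For a knot, $p_K(a)=P_K(a,0)$ belongs to $\Z[a^{\pm2}]$ and satisfies $p_K(1)=1$. Reflection replaces $a$ by $a^{-1}$. For a link with two components $K_1,K_2$ and linking number $\lambda$,
\[
(zP)\big|_{z=0}=(a-a^{-1})\,a^{-2\lambda}\,p_{K_1}p_{K_2}.
\]
An \emph{exponent} of a Laurent polynomial is an integer $j$ such that $a^j$ has a nonzero coefficient. The largest exponent is the degree.

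For a diagram $D$ of a knot $K$ we put $F(D)=a^{w(D)}p_K(a)$. Let $D_+$ and $D_-$ be knot diagrams that differ in one crossing. Smoothing this crossing yields two components with diagrams $D_1$ and $D_2$, and $w(D_\pm)=w(D_1)+w(D_2)+2\lambda\pm1$. Therefore
\begin{equation}\label{eq:skein}
F(D_+)-F(D_-)=(a-a^{-1})\,F(D_1)\,F(D_2).
\end{equation}
The crossings between $D_1$ and $D_2$ have dropped out of the right-hand side. This is the property we are going to exploit.

\section{Pairing}\label{sect:pairing}

We first illustrate the use of~\eqref{eq:skein} on polygons. Hass and Lagarias~\cite{HL} constructed knotted polygons with $N$ edges and writhe of order $N^2$. They asked how large the writhe of an unknotted polygon can be.

\begin{proposition}\label{prop:polygon}
Let $D$ be a regular projection of a polygon of type $K$ with $N$ edges. Then $|w(D)+j|\le N-3$ for every exponent $j$ of $p_K$. In particular, $|w(D)|\le N-3$ for the unknot, and this is sharp for every $N\ge3$.
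\end{proposition}

\begin{proof}
We show by induction that the exponents of $F(D)$ lie in $[3-N,N-3]$ for every diagram $D$ drawn on a planar $N$-gon. If $D$ has no crossing, as for $N=3$, then $F(D)=1$.

Smoothing a crossing gives polygons with $N_1,N_2\ge3$ edges, where $N_1+N_2=N+2$. By~\eqref{eq:skein}, a crossing change thus alters $F$ only by terms with exponents of modulus at most $1+(N_1-3)+(N_2-3)=N-3$. So we may change crossings at will. Choose a crossing for which $D_1$ is a simple loop, and let this loop pass over $D_2$ wherever they cross. The signs of these overcrossings add up to zero, and the new diagram represents the same knot as $D_2$. Its polynomial is therefore $a^{\pm1}F(D_2)$. As $N_2\le N-1$, the induction is complete.

For sharpness, take the vertices $(0,0,0)$, then $((-1)^i,(-1)^ii,i)$ for $1\le i\le N-2$, and finally $(0,0,N-1)$. The height has a single local maximum, so the polygon is unknotted. It has $N-3$ crossings of equal sign.
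\end{proof}

For smooth curves we need a version that takes cancellation between crossings into account. Let $y$ be generic. Its critical points cut it into $\nu$ \emph{branches}. A \emph{pair} $(I,J)$ consists of an ascending compact arc $I$ and a descending compact arc $J$ that contain no critical points and cover the same range of heights. We write $\crs(I,J)$ for the sum of the signs of the crossings between $I$ and $J$. A \emph{pairing} is a finite, possibly empty, family of pairs whose arcs have mutually disjoint interiors.

\begin{proposition}[Pairing]\label{prop:pairing}
Every generic curve of type $K$ has a pairing with at most $2\nu$ pairs $(I_k,J_k)$ such that
\[
w(y)+\deg p_K\le\sum_k\crs(I_k,J_k)+C\nu .
\]
\end{proposition}

\begin{proof}
We attach a polynomial to each subarc of $y$ and follow it while the subarc shrinks. By~\eqref{eq:skein} the subarc may split in two, and the number of critical points will limit how often this can happen.

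(a) \emph{Closing subarcs.} Let $s<t<s+L$ be such that the heights of $y(s)$ and $y(t)$ are different and not special. We close the projection of $y|_{[s,t]}$ by a path that passes over everything. It runs from $y(t)$ horizontally to the far right, then vertically to the height of $y(s)$, and then horizontally to $y(s)$. Call this diagram $D(s,t)$, and let $G(s,t)=F(D(s,t))$. Any other simple overpass would give the same knot type. Moreover,
\begin{equation}\label{eq:wst}
w(D(s,t))=w\big(y|_{[s,t]}\big)+\iota(t)-\iota(s),
\end{equation}
where $\iota(\cdot)$ counts the upward minus the downward passages of $y|_{(s,t)}$ through the horizontal ray to the right of the respective endpoint.

If $(s,t)$ contains no critical point, then $G(s,t)=1$. When one endpoint moves along the curve, the knot type and the terms in~\eqref{eq:wst} stay the same except at the following events.

If the endpoint passes a critical point or the height of the other endpoint, then the knot type is unchanged and each $\iota$ changes by at most one. So $G$ is multiplied by $a^{O(1)}$.

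If the endpoint passes a crossing with the subarc, say $s$ passes $\sigma$ where $(\sigma,u)$ is a crossing and $\sigma<u<t$, we write $\sigma^\pm,u^\pm$ for parameters just after and before $\sigma,u$. In case $\sigma$ is on the upper strand, $D(\sigma^-,t)$ and $D(\sigma^+,t)$ differ by a planar isotopy or a second Reidemeister move, so $G$ is unchanged. Otherwise we change this crossing in $D(\sigma^-,t)$ and apply~\eqref{eq:skein}. One component of the smoothing is the loop $y|_{[\sigma,u]}$. The other one is $y|_{[u,t]}$, closed by the overpass. They have the knot types of $D(\sigma^+,u^-)$ and $D(u^+,t)$. They also have the same values of $w$ up to $O(1)$, because strands away from the crossing contribute equally to all rays that start close to it. Hence
\begin{equation}\label{eq:split}
G(\sigma^-,t)=G(\sigma^+,t)\pm a^{O(1)}(a-a^{-1})\,G(\sigma^+,u^-)\,G(u^+,t).
\end{equation}
The analogous statements hold for the endpoint $t$.

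(b) \emph{Induction.} Let $S_m(s,t)\ge0$ be the maximum of $\sum\crs(I_k,J_k)$ over all pairings in $[s,t]$ with at most $m$ pairs. We claim that there is an absolute constant $C_0$ such that
\begin{equation}\label{eq:claim}
\deg G(s,t)\le S_{2\mu-1}(s,t)+C_0(2\mu-1)
\end{equation}
whenever $(s,t)$ contains exactly $\mu\ge1$ critical points. The proposition follows by taking $t$ just below $s+L$, since then $G(s,t)=a^{w(y)+O(1)}p_K$ and $\mu=\nu$.

Suppose that~\eqref{eq:claim} is known for fewer than $\mu$ critical points. We shrink the interval and stop as soon as one endpoint has passed a critical point. The current interval is denoted by $[s',t']$, and we put
\[
M(s',t')=S_{2\mu-2}(s',t')+C_0(2\mu-2).
\]
When we stop, $\deg G(s',t')\le M(s',t')$ by the induction hypothesis, or because $G(s',t')=1$ if $\mu=1$.

Call a crossing met by an endpoint \emph{inner} if $u$ lies neither on the branch of $s$ nor on that of $t$. The two intervals in the last term of~\eqref{eq:split} then contain $\mu_1,\mu_2\ge1$ critical points with $\mu_1+\mu_2=\mu$. By the induction hypothesis, the product of their polynomials also has degree at most $M(s',t')$. Since the degree of a sum is at most the largest degree of its terms, the number of inner crossings is irrelevant. It remains to handle the crossings between the two end branches.

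(c) \emph{Even $\mu$.} Both end branches ascend or both descend. We treat the first case, the second one being symmetric. We move only $s$, which goes up.

If $y(s)$ is higher than $y(t)$, then all crossings met are inner, because the part of the last branch within $[s,t]$ lies below $y(t)$. Hence
\begin{equation}\label{eq:even}
\deg G(s,t)\le M(s,t)+O(1).
\end{equation}
If $y(s)$ is lower than $y(t)$, then it passes the height of $y(t)$ at most once, and there may be terms in~\eqref{eq:split} with $u$ on the last branch. In such a term $G(u^+,t)=1$, and $y(\sigma^+)$ is higher than $y(u^-)$. So the case just treated applies to $G(\sigma^+,u^-)$, and~\eqref{eq:even} holds again.

(d) \emph{Odd $\mu$.} Now shrinking moves both endpoints in the same vertical direction, say upwards. Let $\eta>0$ be smaller than all differences between the special heights and the two initial heights. We first move the lower endpoint until it is $\eta$ below the higher one, unless we have to stop earlier. Only inner crossings are met. Then we move both endpoints, keeping the height difference $\eta$.

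In this second phase, a crossing that is not inner is a crossing of the two end branches, and it is met by the higher endpoint. Just before this happens, the two endpoints can be joined by a short path that crosses nothing. The crossing is then a kink, so passing it does not change the knot type. In~\eqref{eq:wst}, the first term drops by the sign of the crossing. The only other change concerns the contribution $\chi\in\{0,\pm1\}$ that the end branch of the lower endpoint makes through the ray of the higher one. During this phase $\chi$ changes at no other time. Thus $a^{-\chi}G$ is divided by $a^{\pm1}$, according to the sign, at each crossing of the end branches, and obeys the rules from (a) otherwise.

At any time, the signs of the crossings of the end branches passed so far add up to $\crs(I,J)+O(1)$. Here $(I,J)$ is the pair, possibly void, formed by the two arcs swept in the second phase, restricted to their common range of heights. It does not overlap $[s',t']$. Taking the maximum over the inner crossings and the final state, we obtain
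\begin{align*}
\deg G(s,t)&\le\max\big(\crs(I,J)+M(s',t')\big)+O(1)\\
&\le S_{2\mu-1}(s,t)+C_0(2\mu-2)+O(1).
\end{align*}
The terms $O(1)$ here and in~\eqref{eq:even} do not depend on $C_0$ or $\mu$. Choosing $C_0$ larger than these proves~\eqref{eq:claim}.
\end{proof}

\section{Plies}\label{sect:plies}

Only nearly antiparallel pairs can wind about each other many times. An \emph{$\eps$-ply} consists of two disjoint arcs of $y$ of the form
\[
\xi\mapsto\xi u+m(\xi)\pm\tfrac12d(\xi),\qquad\xi\in\Lambda .
\]
Here $\Lambda$ is a compact interval, $u$ is a unit vector, and $m,d$ take values in $u^\perp$ and satisfy $|m'\pm\frac12d'|\le5\eps$. The curve traverses the first arc with increasing $\xi$ and the second one with decreasing $\xi$. We identify $u^\perp$ with $\Cx$ in such a way that left-handed rotation about $u$ is positive. The \emph{winding angle} $\Theta$ of the ply is the increment of $\arg d$ over $\Lambda$.

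\begin{proposition}\label{prop:plies}
For every $q\in(2,\infty]$ there are $\eps_0,C>0$ with the following property. Let $y$ be a smooth curve of type $K$, $0<\delta\le\Delta_q^*(y)$, and $0<\eps\le\eps_0$. Then $y$ contains $N\le C\TC(y)/\eps$ non-overlapping $\eps$-plies such that
\begin{equation}\label{eq:angles}
\Wr(y)+\deg p_K\le\frac1\pi\sum_{k=1}^N\Theta_k+\frac C\eps\TC(y).
\end{equation}
Moreover, with $\delta'=\delta/(1+C\eps)$ and $r_k=|d_k|/(2\delta')$,
\begin{equation}\label{eq:radii}
r_k\ge1\quad\text{if }q=\infty,\qquad\quad
2\sum_k\int_{\Lambda_k}r_k^{1-q}\dd\xi\le L\quad\text{if }q<\infty .
\end{equation}
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:generic} and Proposition~\ref{prop:pairing}, and cut the pairs at non-special heights into pairs of total curvature at most $\eps$. This leaves at most $C\TC/\eps$ pairs. For~\eqref{eq:angles} it suffices to show that each of them either satisfies $\crs(I,J)=O(1)$ or contains an $\eps$-ply with $\crs(I,J)=\Theta/\pi+O(1)$.

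(a) \emph{Crossings and angles.} Consider two disjoint, oppositely oriented arcs that are graphs over some axis $u$. Let $d$ be their difference over the common range, and let $v\perp u$ be a unit vector. The crossings seen in direction $v$ are the points where $d\in\R v$. The determinant that gives their sign is a positive multiple of $-\det(d,d',u)$, hence of $(\arg d)'$. So, if these crossings are transversal, their signs add up to $\Theta/\pi+O(1)$.

In particular, $\crs(I,J)=\Theta^0/\pi+O(1)$, where $\Theta^0$ is the winding angle of the horizontal difference $d^0$ of $I$ and $J$, taken as a function of the height.

(b) \emph{Transversal pairs.} Let $u_I$ be a value of $y'$ on $I$ and $u_J$ a value of $-y'$ on $J$. Suppose that they enclose an angle larger than $2\eps$. Then $y'|_I$ is closer to $u_I$ than to $u_J$, while $-y'|_J$ is closer to $u_J$ than to $u_I$. Therefore $(u_I-u_J)\cdot d^0$ is strictly increasing. It vanishes at most once, so $|\Theta^0|\le2\pi$ and $\crs(I,J)=O(1)$.

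(c) \emph{Antiparallel pairs.} Otherwise we choose a unit vector $u$ within angle $\eps$ of $u_I$ and a horizontal unit vector $v\perp u$. By Sard's theorem, applied to $\arg d^0$, we can do this in such a way that the crossings of $I$ and $J$ seen in direction $v$ are transversal. Both $y'|_I$ and $-y'|_J$ stay within angle $4\eps$ of $u$. So $I$ and $J$ are graphs over $u$ with slope at most $5\eps$, and over their common range they form an $\eps$-ply. We count the crossings in direction $v$ by (a), once with axis $e_3$ and once with axis $u$. This gives $\Theta=\Theta^0+O(1)$, where $\Theta=0$ if the common range is empty.

At each end $\xi_0$ of the common range we remove an interval of length $|d(\xi_0)|/(20\eps)$. As $|d'|\le10\eps$, we have $|d-d(\xi_0)|\le\frac12|d(\xi_0)|$ there, so $\Theta$ changes by $O(1)$. The remaining interval is $\Lambda$, and we discard the ply if $\Lambda$ is empty. This proves~\eqref{eq:angles}.

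(d) \emph{Radii.} The tangents of the two arcs enclose obtuse angles. For the two points over $\xi\in\Lambda$ we have $\rtp\le|d|/(2\cos4\eps)$, which proves~\eqref{eq:radii} for $q=\infty$.

Let $q<\infty$, $\xi\in\Lambda$, and $d=d(\xi)$. By construction, $|d|\le30\eps|\xi-\xi_0|$ for both ends $\xi_0$. So the untrimmed graphs are defined at $\xi+\tau|d|$ for $|\tau|\le1/(30\eps)$. Let $x$ be the point of one graph over $\xi$, and $\tilde x$ the point of the other graph over $\xi+\tau|d|$. Then $|\tilde x-x|\le(1+5\eps)|d|\sqrt{1+\tau^2}$. The distance of $\tilde x$ from the tangent line at $x$ is at least $|d|\big(1-C\eps(1+|\tau|)\big)$. The contribution of these points $\tilde x$ to the inner integral of $\TP_q$ at $x$ is therefore at least
\[
\frac{|d|^{1-q}}{q(1+5\eps)^{2q}}\int_{|\tau|\le1/(30\eps)}\frac{1-C\eps(1+|\tau|)}{(1+\tau^2)^q}\dd\tau\ \ge\ (1-C\eps)\,c_q|d|^{1-q}.
\]
We integrate over $x$ in both arcs of all plies. The result is at most $c_qL(2\delta)^{1-q}$, which gives~\eqref{eq:radii}.
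\end{proof}

The next lemma estimates the winding angle of a single ply. It is the source of the sharp constant.

\begin{lemma}\label{lem:winding}
Let $z=re^{i\theta}\in C^2([0,\ell],\Cx\setminus\{0\})$. There is a possibly empty interval $\Lambda'\subset[0,\ell]$ such that
\begin{align*}
4\big(\theta(\ell)-\theta(0)\big)\le{}&\int_0^\ell\big(|\ddot z|^2+1\big)\dd t+8+8\pi\\
&+\int_{\Lambda'}\Big(\frac2r-|\ddot z+e^{i\theta}|^2-2r\Big(\dot\theta-\frac1r\Big)^2\Big)\dd t .
\end{align*}
\end{lemma}

\begin{proof}
From $\operatorname{Re}(e^{-i\theta}\ddot z)=\ddot r-r\dot\theta^2$ we obtain the identity
\[
4\dot\theta=|\ddot z|^2+1+\frac2r-|\ddot z+e^{i\theta}|^2-2r\Big(\dot\theta-\frac1r\Big)^2+2\ddot r .
\]
We integrate it over the convex hull $\Lambda'$ of $\{|\dot r|\le2\}$. The last term contributes at most $8$.

The complement of $\Lambda'$ consists of at most two intervals. On each of them, $\dot r=\operatorname{Re}(e^{-i\theta}\dot z)$ has a fixed sign and $|\dot z|\ge2$. Hence $\arg\dot z-\theta$ varies by at most $\pi$, and
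\[
4\Big|\frac{\mathrm d}{\mathrm dt}\arg\dot z\Big|\le2|\ddot z|\le|\ddot z|^2+1 .
\]
Adding the three contributions proves the claim.
\end{proof}

\section{Writhe and bending}\label{sect:writhe}

\begin{theorem}[Writhe inequality]\label{thm:writhe}
Let $q\in(2,\infty]$, let $y$ be a curve of type $K$ with $\Delta_q(y)\ge\delta>0$, and let $j$ be an exponent of $p_K$. Then, for all $\eps\in(0,1]$,
\begin{equation}\label{eq:writhe}
|\Wr(y)+j|\le\frac{1+\eps}{2\pi}\Big(\frac{L^3B(y)}{\delta^2}\Big)^{1/4}+\frac C\eps\TC(y),
\end{equation}
where $C$ depends only on $q$. If $q=\infty$, then also
\begin{equation}\label{eq:linear}
|\Wr(y)+j|\le C\Big(\frac{L^3B(y)}{\delta^2}\Big)^{1/4}\le C\,\frac L\delta .
\end{equation}
\end{theorem}

\begin{proof}
We first assume that $y$ is smooth with $\Delta_q^*(y)\ge\delta$, and that $\eps\le\eps_0$. We keep the remainder terms for later use.

Let $\omega>0$ be arbitrary, and take the plies from Proposition~\ref{prop:plies}. We apply Lemma~\ref{lem:winding} to $z_k=r_ke^{i\theta_k}=d_k/(2\delta')$, regarded as a function of $t=\omega\xi$. The resulting subintervals, expressed in the variable $\xi$, are denoted by $\Lambda_k'\subset\Lambda_k$. We have to sum three terms over $k$.

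First, a graph $\xi\mapsto\xi u+f(\xi)$ has bending density at least $(1+|f'|^2)^{-5/2}|f''|^2$ with respect to $\xi$. For $f_\pm=m\pm\frac12d$ we have $|f_+''|^2+|f_-''|^2=2|m''|^2+\frac12|d''|^2$. Thus
\[
\sum_k\int_{\Lambda_k}\Big(|\ddot z_k|^2+\frac{|m_k''|^2}{\delta^2\omega^4}\Big)\dd\xi\le(1+C\eps)\frac{B(y)}{2\delta^2\omega^4}.
\]
Second, $\sum_k|\Lambda_k|\le L/2$.

Third, let $\gamma=\frac{q-2}{q-1}$ and $g(r)=\gamma-\frac1r+\frac{r^{1-q}}{q-1}$ for $q<\infty$. As $g(1)=0$ and $g'(r)=r^{-2}-r^{-q}$, the function $g$ is nonnegative and bounded away from zero outside any neighborhood of $1$. For $q=\infty$ we put $\gamma=1$ and $g(r)=1-\frac1r$, which has the same properties on $[1,\infty)$. By~\eqref{eq:radii},
\[
\sum_k\int_{\Lambda_k'}\Big(\frac2{r_k}+2g(r_k)\Big)\dd\xi\le L-\gamma\Big(L-2\sum_k|\Lambda_k'|\Big).
\]

Combining these estimates with Lemma~\ref{lem:winding} and~\eqref{eq:angles}, we arrive at
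\begin{equation}\label{eq:master}
\frac{4\pi}\omega\Big(\Wr(y)+\deg p_K-\frac C\eps\TC(y)\Big)+Q\le(1+C\eps)\frac{B(y)}{2\delta^2\omega^4}+\frac{3L}2
\end{equation}
with the nonnegative remainder
\begin{align*}
Q&=\gamma\Big(L-2\sum_k|\Lambda_k'|\Big)+\sum_k\int_{\Lambda_k'}h_k\dd\xi,\\
h_k&=|\ddot z_k+e^{i\theta_k}|^2+2r_k\Big(\dot\theta_k-\frac1{r_k}\Big)^2+2g(r_k)+\frac{|m_k''|^2}{\delta^2\omega^4}.
\end{align*}

We now choose $\omega^4=B(y)/(\delta^2L)$, drop $Q$, and replace $\eps$ by a small multiple of itself. This bounds $\Wr(y)+\deg p_K$, and hence $\Wr(y)+j$, by the right-hand side of~\eqref{eq:writhe}. The bound for $-\Wr(y)-j$ follows by reflection. General curves are covered by Section~\ref{sect:approx}.

If $q=\infty$, then $B\le L/\delta^2$. Hence $\TC\le\sqrt{LB}\le(L^3B/\delta^2)^{1/4}\le L/\delta$, which gives~\eqref{eq:linear}.
\end{proof}

We turn to the case of near equality. The left-handed double helix of radius $\delta$ and pitch $2\pi/\omega$ consists of the two strands
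\[
H_\pm(\xi)=(\pm\delta\cos\omega\xi,\ \mp\delta\sin\omega\xi,\ \xi).
\]
From now on we consider sequences of curves of fixed length and knot type, together with sequences of positive numbers $\delta,\omega$. We suppress the index.

\begin{definition}\label{def:plectoneme}
A sequence of curves is \emph{plectonemic} with parameters $\delta,\omega$ if for all $A,\eta>0$ the following holds for every $s$ outside a set of measure $o(L)$. There are a proper rigid motion $\Phi$ and parametrizations $Y_\pm:[-A/\omega,A/\omega]\to\R^3$ of two disjoint arcs of $y$, exactly one of which preserves the orientation, such that
\[
Y_+(0)=y(s)\qquad\text{and}\qquad|Y_\pm-\Phi\circ H_\pm|\le\eta\delta .
\]
\end{definition}

Note that the window contains arbitrarily many turns, while the error is small even compared with the radius.

\begin{proposition}[Rigidity]\label{prop:rigidity}
Let $q\in(2,\infty]$. Suppose that $\delta\omega\to0$, $\Delta_q(y)\ge(1-o(1))\delta$, and
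\[
\Wr(y)\ge(1-o(1))\frac{\omega L}{2\pi},\qquad B(y)\le(1+o(1))\,\delta^2\omega^4L .
\]
Then the sequence is plectonemic with parameters $\delta,\omega$.
\end{proposition}

\begin{proof}
The conclusion is not affected if $y$ is changed uniformly by $o(\delta)$, or $\delta$ by a factor $1+o(1)$. By Section~\ref{sect:approx} we may thus assume that $y$ is smooth and $\Delta_q^*(y)\ge\delta$.

We have $2\pi\le\TC(y)\le C\delta\omega^2L$, so $\omega L\to\infty$. With $\eps=(\delta\omega)^{1/2}$ we get $\TC(y)/\eps=o(\omega L)$. Hence $N=o(\omega L)$, and~\eqref{eq:master} yields $Q=o(L)$. In particular, $\sum_k|\Lambda_k'|=L/2-o(L)$.

Fix $A$. Call $\xi_0\in\Lambda_k'$ \emph{good} if the window $W=[\xi_0-A/\omega,\xi_0+A/\omega]$ lies in $\Lambda_k'$ and
\[
\omega\int_Wh_k\dd\xi\le(Q/L)^{1/2}.
\]
By Fubini's theorem and Markov's inequality, the other points have total measure at most $2AN/\omega+2A(QL)^{1/2}=o(L)$. So the part of the curve lying over good points has length $L-o(L)$. It suffices to show that along any sequence of good points, after passing to a subsequence, the two arcs over $W$ are $o(\delta)$-close to a double helix.

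We shift $\xi_0$ to $0$ and drop $k$. On $\{|t|\le A\}$ the functions $\ddot z$ are bounded in $L^2$, so $z$ differs from an affine function by a bounded amount. Moreover, $|z|\to1$ in measure. Therefore the affine parts are bounded as well, and $z$ is bounded in $H^2$. A subsequence converges in $C^1$, and the limit has modulus one. Thus $r\to1$ uniformly and $\dot\theta\to1$ in $L^2$. We conclude that $z\to e^{i(t+\theta_0)}$ uniformly for some $\theta_0$.

For the mean curve, Taylor's formula gives
\[
|m(\xi)-m(0)-\xi m'(0)|\le(A/\omega)^{3/2}\|m''\|_{L^2(W)}=o(\delta).
\]
Consequently, the two arcs are
\[
m(0)+\xi\big(u+m'(0)\big)\pm\delta e^{i(\omega\xi+\theta_0)}+o(\delta),\qquad|\xi|\le A/\omega .
\]
A rotation by an angle $O(\eps)$ takes $u$ to the direction of $u+m'(0)$. Applied to the third term, it changes this term by $O(\eps\delta)$. As $1\le|u+m'(0)|\le1+C\eps^2$, passing to arclength on the axis changes the phase by $O(A\eps^2)$. Both errors amount to $o(\delta)$. Finally, a half-turn about the axis exchanges $H_+$ and $H_-$, so either arc can serve as $Y_+$.
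\end{proof}

\section{Comparison curves}\label{sect:comparison}

The upper bound is provided by a straight double helix with two small caps, one of which may carry the knot.

\begin{lemma}\label{lem:comparison}
There are $c,C>0$ depending only on $K$ with the following property. Let $n\ge0$, $\omega=2\pi n/L$, $\delta\le cL$, and $\delta\omega\le c$. Then there is a smooth curve $y$ of type $K$ and length $L$ with $\Delta_\infty(y)\ge\delta$, $|\Wr(y)-n|\le C$, and
\begin{equation}\label{eq:upper}
B(y)\le\delta^2\omega^4L\,(1+C\delta^2\omega^2)+C\delta\omega^2+C/L .
\end{equation}
For $2<q<\infty$ it satisfies $\Delta_q(y)\ge(1-o(1))\delta$ as $\delta\omega+\delta/L\to0$.
\end{lemma}

\begin{proof}
It suffices to construct a curve of length at most $L$. Dilating it to length $L$ preserves $\Wr$ and improves the other bounds.

(a) \emph{Construction.} Fix a smooth knot $\Gamma$ of type $K$ that meets the slab $\{|x_3|\le1\}$ exactly in the two vertical segments through $(\pm1,0,0)$. Let
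\[
R=\min\Big\{c_1L,\frac1{\delta\omega^2}\Big\},\qquad h=\frac{L-C_1R}{2\sqrt{1+4\delta^2\omega^2}} .
\]
Here $C_1$ is chosen large, then $c_1$ small, and then $c$ small. In particular, $R/\delta$ is as large as we please.

Let $r:\R\to[\delta,R]$ be smooth with $r=\delta$ on $[0,h]$, $r=R$ outside $[-4R,h+4R]$, $|r'|\le\frac12$, and $|r''|\le C/R$. Let $\zeta:\R\to[0,1]$ be smooth, supported in $[0,h]$, and equal to $1$ on $[R,h-R]$, with $|\zeta'|\le C/R$. For $\tilde\omega\in[0,2\omega]$ we put $\varphi(x)=\tilde\omega\int_0^x\zeta$ and $f=r\,(\cos\varphi,-\sin\varphi)$. We take the two strands
\[
x\mapsto(\pm f(x),x),\qquad-5R\le x\le h+5R,
\]
and close them by rotated and translated copies of the caps $R\,(\Gamma\cap\{\pm x_3\ge0\})$. The resulting curve is smooth, has type $K$, and has length at most $2h\sqrt{1+4\delta^2\omega^2}+C_1R=L$.

(b) \emph{Writhe.} On the strands let $b$ be the outward unit normal in the vertical plane through the axis. On the caps we extend it by a fixed director of $\Gamma$. Untwisting is an isotopy of framed curves, so $\Lk$ is the same as for $\Gamma$. The twist rate vanishes on the strands outside $[0,h]$. Over $[0,h]$, each strand has $\beta\dd s=-\varphi'(1+\delta^2\varphi'^2)^{-1/2}\dd x$. Thus
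\[
\Wr(y)-\Wr(\Gamma)=\frac1\pi\int_0^h\frac{\varphi'\dd x}{\sqrt{1+\delta^2\varphi'^2}}\ge\frac{\tilde\omega L}{2\pi}\Big(1-C\frac RL-C\delta^2\omega^2\Big).
\]
The integral is continuous in $\tilde\omega$ and vanishes for $\tilde\omega=0$. So $\Wr(y)=\Wr(\Gamma)+n$ for some $\tilde\omega\le\omega(1+CR/L+C\delta^2\omega^2)\le2\omega$.

(c) \emph{Bending.} Over $[0,h]$ we have $|f''|^2=\delta^2(\varphi'^4+\varphi''^2)$. This bounds both the squared curvature and the bending density with respect to $x$. The rest of the curve has length at most $CR$ and curvature at most $C/R$. Hence $B(y)\le\delta^2\tilde\omega^4L+C/R$, which gives~\eqref{eq:upper}. Also $|y''|\le C/R\le1/\delta$.

(d) \emph{Thickness.} Consider a chord that is perpendicular to the curve at both ends. It cannot join two points of the same strand, as $|f'|\le\frac12$. If it joins the two strands at heights $x$ and $\tilde x$, then its squared length is at least
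\[
4\delta^2\cos^2\frac{\varphi(x)-\varphi(\tilde x)}2+(x-\tilde x)^2\ge4\delta^2+(1-\delta^2\tilde\omega^2)(x-\tilde x)^2\ge4\delta^2 .
\]
If one end lies in a cap, then either the heights differ by at least $R$, or the chord is congruent to a chord of the same kind of $R\Gamma$. In both cases its length is at least $2\delta$. So $\Delta_\infty(y)\ge\delta$.

(e) \emph{Tangent-point energy.} Let $\delta\omega+\delta/L\to0$, so that $R/\delta\to\infty$. By~\eqref{eq:Deltaq} it suffices to show, uniformly in $s$, that
\[
\frac1{2^qq}\int\frac{\dd t}{\rtp(s,t)^q}\le(c_q+o(1))(2\delta)^{1-q}.
\]
Fix $A>1$. The length of the curve in any ball is at most $C$ times the radius, and $2\rtp(s,t)\ge|y(t)-y(s)|$. So the points outside the ball of radius $A\delta$ about $y(s)$ contribute at most $C(A\delta)^{1-q}$.

Inside this ball, the arc through $y(s)$ satisfies $\rtp\ge R/C$ and contributes $o(\delta^{1-q})$. The only other part of the curve that can enter the ball is the opposite strand, and then $r\le CA\delta$ there. Since $r-\delta\ge0$, we have $|r'|^2\le2\|r''\|_\infty(r-\delta)\le CA\delta/R$, so the slopes of both strands tend to zero. After dilation by $1/\delta$, the strands converge along subsequences in $C^1_{\mathrm{loc}}$ to parallel lines at distance at least $2$. The opposite strand thus contributes at most $(c_q+o(1))(2\delta)^{1-q}$. Letting $A\to\infty$ finishes the proof.
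\end{proof}

In the regime~\eqref{eq:regime} these curves satisfy $\TC(y)=o(n)$. They show that the factor $1/(2\pi)$ in~\eqref{eq:writhe} cannot be lowered for any $K$ and any $q$.

\section{Ground states}\label{sect:ground}

We return to~\eqref{eq:P} with $n>0$ and $\omega=2\pi n/L$. For $q=\infty$ the radius $\delta$ is given. For $q<\infty$ we define it by
\begin{equation}\label{eq:delta}
\varkappa\,\delta^2\omega^4=(q-1)\,c_q\,\varrho\,(2\delta)^{1-q}.
\end{equation}

\begin{theorem}[Plectonemic ground states]\label{thm:main}
Fix $K$, $L$, $\varkappa$, and $q\in(2,\infty]$. Let $n$ and $\varrho$, or $n$ and $\delta$ if $q=\infty$, vary in such a way that $\delta n/L\to0$ and $\delta n^2/L\to\infty$. Then
\[
\inf E=(1+o(1))\,\frac{q+1}{q-1}\cdot\frac{8\pi^4\varkappa\,\delta^2n^4}{L^3},
\]
with $\frac{q+1}{q-1}=1$ for $q=\infty$. Every sequence of admissible rods with $E[y,b]\le(1+o(1))\inf E$ satisfies $\Wr(y)=(1+o(1))n$, and its centerlines are plectonemic with parameters $\delta,\omega$.
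\end{theorem}

\begin{proof}
Let $E_0=\frac\varkappa2\delta^2\omega^4L=8\pi^4\varkappa\delta^2n^4/L^3$. For $q<\infty$, \eqref{eq:Deltaq} and~\eqref{eq:delta} give
\[
\varrho\TP_q(y)=\frac2{q-1}\,\lambda^{1-q}E_0,\qquad\text{where }\lambda=\frac{\Delta_q(y)}\delta .
\]

The assumptions imply $n\to\infty$, $\delta/L\to0$, and $\delta\omega^2+1/L=o(E_0)$. We equip the curves from Lemma~\ref{lem:comparison} with a director of linking number $n$ for which equality holds in~\eqref{eq:reduced}. This yields $\inf E\le(1+o(1))\frac{q+1}{q-1}E_0$.

Now let $E[y,b]\le(1+o(1))\inf E$. By~\eqref{eq:reduced},
\[
\TC(y)+|n-\Wr(y)|\le C\sqrt{LE_0}\le C\delta\omega\,n .
\]
In particular, $\Wr(y)=(1+o(1))n$. We apply Theorem~\ref{thm:writhe} with $\Delta_q(y)=\lambda\delta$ in place of $\delta$ and with $\eps=(\delta\omega)^{1/2}$. The terms $j$ and $\TC(y)/\eps$ are $o(n)$, so
\[
\tfrac\varkappa2B(y)\ge(1-o(1))\,\lambda^2E_0 .
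\]
For $q=\infty$ we have $\lambda\ge1$, and the lower bound follows. For $q<\infty$ we obtain
\[
E[y,b]\ge(1-o(1))\Big(\lambda^2+\frac2{q-1}\lambda^{1-q}\Big)E_0 .
\]
The bracket tends to infinity as $\lambda\to0$ or $\lambda\to\infty$, and it attains its minimum $\frac{q+1}{q-1}$ only at $\lambda=1$. This proves the formula for $\inf E$.

In both cases, comparison with the upper bound shows that $\lambda\to1$ and $B(y)=(1+o(1))\delta^2\omega^4L$. Hence Proposition~\ref{prop:rigidity} applies.
\end{proof}

For finite $q$ the assumptions read $\varrho n^{q-3}\to0$ and $\varrho n^{2q-2}\to\infty$. If $2<q<3$, they hold for every fixed $\varrho>0$ as $n\to\infty$, and the minimal energy grows like $n^{4(q-1)/(q+1)}$.

For rods of positive thickness we can cover all linking numbers.

\begin{theorem}[Scaling law]\label{thm:scaling}
Let $q=\infty$. There are $c,C>0$, depending only on $K$ and $\varkappa$, such that for all $n\in\Z$ and $0<\delta\le cL$,
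\[
c\ \le\ \frac{L\,\inf E}{1+\min\{\delta^2n^4/L^2,\ n^2\}}\ \le\ C .
\]
If $\delta|n|/L\to\infty$, then $\inf E=(1+o(1))\,2\pi^2n^2/L$.
\end{theorem}

\begin{proof}
By reflection we may assume $n\ge0$. Any admissible rod has $B(y)\ge4\pi^2/L$. Since $(L^3B/\delta^2)^{1/4}\ge2\pi$, the exponent $j$ in~\eqref{eq:linear} can be absorbed into the constant, so
\[
|\Wr(y)|\le C\big(L^3B(y)/\delta^2\big)^{1/4}\le CL/\delta .
\]
If $\Wr(y)\ge n/2$, this gives $B(y)\ge c\delta^2n^4/L^3$. Otherwise the last term in~\eqref{eq:reduced} is at least $\pi^2n^2/(2L)$. If $\delta n/L\to\infty$, then $\Wr(y)=o(n)$, and this term is $(1+o(1))2\pi^2n^2/L$. This proves the lower bounds.

If $\delta\omega$ is small enough for Lemma~\ref{lem:comparison}, then~\eqref{eq:upper} gives $\inf E\le C(\delta^2\omega^4L+1/L)$, and $\delta^2n^4/L^2\le Cn^2$. Otherwise $n^2\le C\delta^2n^4/L^2$. We then take the curve that the lemma provides for $n=0$ and twist its director uniformly to linking number $n$. Its energy is at most $\big(2\pi^2(n+C)^2+C\big)/L$, which proves the remaining upper bounds.
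\end{proof}

\begin{remark}
Theorem~\ref{thm:main} determines the local shape of minimizers. It does not describe the end loops or decide whether the plectoneme branches, as these features contribute to the energy at lower order. When $\delta n^2/L$ or $\delta n/L$ tends to a positive constant, we obtain the order of magnitude of the minimal energy but not its exact asymptotics.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BR}
S.~Bartels and Ph.~Reiter.
Numerical solution of a bending-torsion model for elastic rods.
\emph{Numer. Math.}, 146:661--697, 2020. arXiv:1911.07024.

\bibitem{BS}
G.~Buck and J.~Simon.
Thickness and crossing number of knots.
\emph{Topology Appl.}, 91:245--257, 1999.

\bibitem{Ca}
G.~C\u alug\u areanu.
Sur les classes d'isotopie des n\oe uds tridimensionnels et leurs invariants.
\emph{Czechoslovak Math. J.}, 11:588--625, 1961.

\bibitem{CDG}
J.~Cantarella, D.~DeTurck, and H.~Gluck.
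Upper bounds for the writhing of knots and the helicity of vector fields.
In \emph{Knots, braids, and mapping class groups}, AMS/IP Stud. Adv. Math.~24. Amer. Math. Soc., 2001.

\bibitem{CAN1}
N.~Clauvelin, B.~Audoly, and S.~Neukirch.
Mechanical response of plectonemic DNA: an analytical solution.
\emph{Macromolecules}, 41:4479--4483, 2008.

\bibitem{CAN2}
N.~Clauvelin, B.~Audoly, and S.~Neukirch.
Matched asymptotic expansions for twisted elastic knots: a self-contact problem with non-trivial contact topology.
\emph{J. Mech. Phys. Solids}, 57:1623--1656, 2009.

\bibitem{CS}
B.~D. Coleman and D.~Swigon.
Theory of supercoiled elastic rings with self-contact and its application to DNA plasmids.
\emph{J. Elasticity}, 60:173--221, 2000.

\bibitem{Di}
Y.~Diao.
Braid index bounds ropelength from below.
\emph{J. Knot Theory Ramifications}, 29, 2020. arXiv:1901.10663.

\bibitem{FW}
J.~Franks and R.~F. Williams.
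Braids and the Jones polynomial.
\emph{Trans. Amer. Math. Soc.}, 303:97--108, 1987.

\bibitem{Fu}
F.~B. Fuller.
The writhing number of a space curve.
\emph{Proc. Natl. Acad. Sci. USA}, 68:815--819, 1971.

\bibitem{GRM}
H.~Gerlach, Ph.~Reiter, and H.~von~der Mosel.
The elastic trefoil is the doubly covered circle.
\emph{Arch. Ration. Mech. Anal.}, 225:89--139, 2017.

\bibitem{GM}
O.~Gonzalez and J.~H. Maddocks.
Global curvature, thickness, and the ideal shapes of knots.
\emph{Proc. Natl. Acad. Sci. USA}, 96:4769--4773, 1999.

\bibitem{GMSM}
O.~Gonzalez, J.~H. Maddocks, F.~Schuricht, and H.~von~der Mosel.
Global curvature and self-contact of nonlinearly elastic curves and rods.
\emph{Calc. Var. Partial Differential Equations}, 14:29--68, 2002.

\bibitem{HL}
J.~Hass and J.~C. Lagarias.
Affine isoperimetric inequalities for piecewise linear surfaces.
arXiv:math/0202179, 2002.

\bibitem{IS}
T.~A. Ivey and D.~A. Singer.
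Knot types, homotopies and stability of closed elastic rods.
\emph{Proc. London Math. Soc. (3)}, 79:429--450, 1999.

\bibitem{LM}
W.~B.~R. Lickorish and K.~C. Millett.
A polynomial invariant of oriented links.
\emph{Topology}, 26:107--141, 1987.

\bibitem{LSDR}
R.~A. Litherland, J.~Simon, O.~Durumeric, and E.~Rawdon.
Thickness of knots.
\emph{Topology Appl.}, 91:233--244, 1999.

\bibitem{MS}
J.~F. Marko and E.~D. Siggia.
Statistical mechanics of supercoiled DNA.
\emph{Phys. Rev. E}, 52:2912--2938, 1995.

\bibitem{Mil}
J.~W. Milnor.
On the total curvature of knots.
\emph{Ann. of Math. (2)}, 52:248--257, 1950.

\bibitem{Miu}
T.~Miura.
Milnor's inequality and circular elastic knots.
arXiv:2609.27643, 2026.

\bibitem{Mo}
H.~R. Morton.
Seifert circles and knot polynomials.
\emph{Math. Proc. Cambridge Philos. Soc.}, 99:107--109, 1986.

\bibitem{Pr}
J.~H. Przytycki.
The first coefficient of Homflypt and Kauffman polynomials: Vertigan proof of polynomial complexity using dynamic programming.
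In \emph{Knots, links, spatial graphs, and algebraic invariants}, Contemp. Math.~689. Amer. Math. Soc., 2017.

\bibitem{RM}
Ph.~Reiter and H.~von~der Mosel.
Elastic BB knots are multifold circles.
arXiv:2609.22575, 2026.

\bibitem{SM}
F.~Schuricht and H.~von~der Mosel.
Euler--Lagrange equations for nonlinearly elastic rods with self-contact.
\emph{Arch. Ration. Mech. Anal.}, 168:35--82, 2003.

\bibitem{THN}
J.~M.~T. Thompson, G.~H.~M. van~der Heijden, and S.~Neukirch.
Supercoiling of DNA plasmids: mechanics of the generalized ply.
\emph{Proc. R. Soc. Lond. A}, 458:959--985, 2002.

\end{thebibliography}

\end{document}
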